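\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Leg}{Leg}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Fix}{\mathbf{Fix}}
\newcommand{\Sch}{\mathbf{Sch}}
\newcommand{\St}{\mathbf{St}}
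\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lm}{\mathrm{L}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\ra}{\mathrm{r}}
\newcommand{\la}{\mathrm{l}}
\newcommand{\eps}{\varepsilon}

\title{Perverse schobers on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spherical functors and spherical complexes are regarded as categorified perverse sheaves, or perverse schobers, on particular stratified spaces. We construct a sheaf of $\infty$-categories of perverse schobers for every complex manifold and every conic Lagrangian singular support. Its stalks consist of semiorthogonal decompositions fixed by the braid monodromy of a test function, and the main point is that they do not depend on this function. For a linear flag we recover spherical complexes. We also obtain the Radon invariance conjectured by Okitani for plane curves, and its analogue in all dimensions.
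\end{abstract}

\tableofcontents

\section{Introduction}

A perverse sheaf on a complex manifold is governed by its vanishing cycles. At an isolated critical point of a holomorphic function these form a single vector space. A perturbation of the function splits this space into the contributions of Morse points, and the splitting changes by the Picard-Lefschetz formulas when the critical values move. In \cite{KS14}, Kapranov and Schechtman proposed to categorify perverse sheaves to \emph{perverse schobers}, replacing vector spaces by stable $\infty$-categories.

So far this has been done case by case, by lifting a quiver description of the perverse sheaves in question. There are such definitions for Riemann surfaces \cite{KS14,Ch22}, hyperplane arrangements \cite{BKS18} and symmetric powers of $\CC$ \cite{DW25}. For the flag
\[
\{0\}\subset\CC\subset\dots\subset\CC^n
\]
the proposal of \cite{CDW23} is to use \emph{spherical complexes}, that is, chain complexes of stable $\infty$-categories with spherical differentials. This motivated the categorified Dwyer-Kan correspondence of \cite{He23}. Its paracyclic form, conjectured there, is proven in \cite{He26}:

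\begin{theorem*}
The $\infty$-categories of $2$-paracyclic stable $\infty$-categories and of connective spherical complexes are equivalent.
\end{theorem*}

What has been missing is a general definition from which such descriptions can be derived. The closest work is that of Okitani \cite{Ok26}. Following the approach of \cite{GMV05} to perverse sheaves, he defines microlocal schobers on the conormal of a hypersurface germ. To glue such local models one needs their invariance under contact transformations. Okitani conjectures invariance under the Radon transform for plane curves, and proves it on objects for the curves $y^m=x^n$.

We prove the required invariance in general and carry out the gluing. Let $X$ be a complex manifold and $\Lambda\subset T^*X$ a closed conic complex Lagrangian subvariety, with arbitrary singularities. A \emph{test function} at $p\in\Lambda$ is a holomorphic germ $\varphi$ such that $p$ is an isolated intersection point of $\Lambda$ with the graph of $d\varphi$. Generic linear perturbations of $\varphi$ have the same number $\mu$ of distinct critical values, whose monodromy is a subgroup $\Gamma_\varphi$ of the braid group on $\mu$ strands. The braid group acts by mutation on semiorthogonal decompositions of length $\mu$, provided that all mutations exist, which we always assume. Our main result is the following:

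\begin{theorem*}
There is a sheaf of $\infty$-categories $\Sch_\Lambda$ on $\Lambda$, depending on no choices, with the following property. For every $p\in\Lambda$ and every test function $\varphi$ at $p$, the stalk of $\Sch_\Lambda$ at $p$ is equivalent to the $\infty$-category of stable $\infty$-categories with a semiorthogonal decomposition of length $\mu$ fixed by $\Gamma_\varphi$.
\end{theorem*}

We call the global sections \emph{perverse schobers on $X$ with singular support in $\Lambda$}. Note that $\mu$ and $\Gamma_\varphi$ vary with $\varphi$, so the theorem compares decompositions of different lengths. The definition has the expected properties:

\begin{theorem*}
\begin{enumerate}[$(1)$]
\item Perverse schobers for the flag in $\CC^n$ are spherical complexes in degrees $0,\dots,n$. For $n=1$ they are spherical functors.
\item For every isolated hypersurface singularity, the decompositions fixed by its braid monodromy group form an $\infty$-category equivalent to that of stable $\infty$-categories.
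\item Microlocal schobers on hypersurface germs are invariant under the Radon transform, in every dimension.
\item The Grothendieck groups of a germ of a perverse schober, if of finite rank, give rise to a germ of a perverse sheaf.
\end{enumerate}
\end{theorem*}

The proof uses polar curves, in the spirit of \cite{Ga79}, to reduce to plane curves. There we construct a categorified Legendre transform in two ways. The first is a Gale duality and shows that the transform is invertible. For $y^m=x^n$ such a duality appears in \cite{Ok26}, and for Stokes data of vector spaces in \cite{DH26}. The second is an algebraic version of Seidel's matching cycles \cite{Sei08} and shows that the transform is compatible with deformations. The use of mutations to categorify Stokes data goes back to \cite{Ku20,KSS20}. For braid monodromy groups of singularities see \cite{Lo06}.

Sections \ref{sec:thimbles} and \ref{sec:fronts} contain the categorical and geometric preliminaries. Section \ref{sec:legendre} treats plane curves, and Section \ref{sec:sheaf} proves the main result. The four consequences are derived in Section \ref{sec:comparison}. We end with some questions that remain open.

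\section{Thimble systems}\label{sec:thimbles}

\subsection{Semiorthogonal decompositions}

We write $\St$ for the $\infty$-category of small stable $\infty$-categories. Functors between them are exact, and $\Hom$ denotes mapping spectra. A functor $F$ is \emph{adjointable} if it has left and right adjoints $F^\la,F^\ra,\dots$ of all orders. Such functors are closed under composition and cofibers. We put
\[
T_F=\cof(FF^\ra\to\id),\qquad C_F=\cof(\id\to F^\ra F).
\]
If both are equivalences, $F$ is \emph{spherical}. In this case $F$ is adjointable, $T_F^{-1}=\fib(\id\to FF^\la)$, and the canonical maps $F^\la[-1]\to F^\ra T_F^{-1}$ and $F^\la T_F\to F^\ra[1]$ are equivalences \cite{AL17,DKSS21,Ch23}.

A \emph{decomposition} $\C=\langle\A_1,\dots,\A_m\rangle$ is a semiorthogonal decomposition, with $\Hom(\A_j,\A_i)=0$ for $i<j$, whose inclusions are adjointable. We denote its projections by $p_i$. For an adjointable inclusion $\iota:\A\to\C$, let $\Lm_\A=T_\iota$ and let $\Rm_\A=\fib(\id\to\iota\iota^\la)$ be its left adjoint. The mutations
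\[
\sigma_i:(\A_i,\A_{i+1})\longmapsto(\A_{i+1},\Rm_{\A_{i+1}}\A_i)
\]
define an action of the braid group on decompositions \cite{BK89}. The inverse half twist gives the \emph{left dual} $\langle\A'_m,\dots,\A'_1\rangle$, where
\[
\A_i'=p_i^\ra(\A_i)=\Lm_{\A_1}\cdots\Lm_{\A_{i-1}}\A_i .
\]
The inverse full twist replaces each $\A_i$ by $\A_i^{\perp\perp}$. Hence a decomposition is fixed by the full twist if and only if it is an orthogonal sum. A decomposition with two terms is fixed by $\sigma^3$ if and only if its gluing functor is an equivalence, and by $\sigma^4$ if and only if it is spherical \cite{HLS16,DKSS21,DKS23}.

A functor out of $\langle\A_1,\dots,\A_m\rangle$ is \emph{directed} if it induces equivalences on $\Hom(\A_i,\A_j)$ for all $i<j$. Adjointable functors $F_i:\A_i\to\B$ extend in an essentially unique way to a directed functor
\[
\Sigma:\Dir(F_1,\dots,F_m)=\langle\A_1,\dots,\A_m\rangle\longrightarrow\B .
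\]
For $m=2$ the objects of the source are the triples $(a_1,a_2,F_1a_1\to F_2a_2)$ and $\Sigma$ is the fiber. The general case follows by iteration. If the $F_i$ are inclusions we write $\Dir(\A_1,\dots,\A_m)$. For $m=2$ we have $p_2\Sigma^\ra=F_2^\ra$ and $p_1\Sigma^\ra=F_1^\ra T_{F_2}$, which gives the formula (cf.\ \cite{Ba20})
\begin{equation}\label{eq:product}
T_\Sigma\simeq T_{F_1}\cdots T_{F_m}.
\end{equation}

\subsection{Decompositions indexed by paths}

Let $S\subset\CC$ be finite. A \emph{path} is an embedded path from a point of $S$ to $+\infty$ avoiding the other points, taken up to isotopy. A \emph{distinguished system} consists of disjoint paths, one from each point, ordered from top to bottom at $+\infty$. The braid group acts simply transitively on distinguished systems.

\begin{definition}
A \emph{thimble system} on $S$ is a stable $\infty$-category $\C$ with an equivariant assignment of decompositions to distinguished systems. Here $\sigma_i$ is the counterclockwise half twist. The component belonging to a path $\gamma$ depends only on $\gamma$ and is called the \emph{thimble} $\C_\gamma$. A morphism is a functor which carries each thimble into the corresponding thimble.
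\end{definition}

A thimble system is thus determined by one arbitrary decomposition, and it is transported uniquely when $S$ moves. Thimbles starting at the same point are canonically identified by mutations. Replacing $+\infty$ by another direction amounts to rotating $S$, and we do so when convenient.

Let $O$ be a disc with a \emph{tail}, that is, a path from $\partial O$ to $+\infty$. The paths which run inside $O$ and then along the tail generate a thimble system $\C_O\subset\C$ on $S\cap O$. Up to a rotation of $O$, different tails give systems which are identified by mutations.

\begin{remark}\label{rem:natural}
A morphism of thimble systems preserves all the decompositions, so it commutes with all adjoints of the inclusions of thimbles. Our constructions use only these adjoints, their units and counits, finite limits and direct sums. They can therefore be performed in $\Fun(I,\St)$ for any $I$, and are functorial.
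\end{remark}

\subsection{Spherical systems and matching functors}

A \emph{spherical system} is a thimble system $\D$ with a functor $\partial$ which is directed for every distinguished system and spherical on every thimble.

\begin{lemma}\label{lem:hurwitz}
If the $F_i$ are spherical, then $\Dir(F_1,\dots,F_m)$ with $\partial=\Sigma$ is a spherical system. The mutation $\sigma_i$ replaces $(F_i,F_{i+1})$ by $(F_{i+1},T_{F_{i+1}}^{-1}F_i)$.
\end{lemma}
\begin{proof}
Put $F=F_{i+1}$. The mutation of $a\in\A_i$ is $\Rm a=\fib(a\to F^\la F_ia)$, and $\partial\Rm a=T_F^{-1}F_ia$. For $b\in\A_{i+1}$ the map $\Hom(b,\Rm a)\to\Hom(\partial b,\partial\Rm a)$ is induced by the equivalence $F^\la[-1]\to F^\ra T_F^{-1}$. For the other pairs of components, directedness is inherited by extensions. The case of $\sigma_i^{-1}$ is dual.
\end{proof}

Let $\C^{(k)}$ be obtained from a thimble system $\C$ by applying the inverse full twist $k$ times, and put $\tilde\C=\bigoplus_{k\in\ZZ}\C^{(k)}$. As the full twist is central, every braid fixing $\C$ fixes $\tilde\C$. The next lemma adapts constructions of \cite{Seg18} and \cite{HLS16}.

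\begin{lemma}\label{lem:unfold}
The system $\tilde\C$ is naturally a spherical system. The cotwist of $\partial$ on each thimble lowers the degree $k$ by one.
\end{lemma}
\begin{proof}
Let $\partial$ send a graded object to the finitely supported sequence $\ZZ\to\C$ with zero transition maps. Its adjoints are $(\partial^\ra s)_k=\fib(s_k\to s_{k+1})$ and $(\partial^\la s)_k=\cof(s_{k-1}\to s_k)$. The Koszul sequence $\partial\partial^\ra s\to s\to s_{\bullet+1}$ shows that $T_\partial$ is an equivalence.

The only morphisms added by $\partial$ are $\Hom_\C(a,b)[-1]$, for $a$ of degree $k$ and $b$ of degree $k+1$. Since $\Hom(\A_i,\A_j^{\perp\perp})=0$ for $i<j$, the functor $\partial$ is directed for every distinguished system. Let $F$ be its restriction to a thimble. In each degree, $C_F$ is a shift of a mutation equivalence $\A^{\perp\perp}\to\A$. The thimble is the first term of one decomposition and the last term of another. By \eqref{eq:product}, $T_F$ therefore has a right and a left inverse.
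\end{proof}

Let $(\D,\partial)$ be a spherical system and $\rho$ an embedded arc which joins two points of $S$ and avoids the others. Let $\tau_\rho$ be the counterclockwise half twist along $\rho$. A distinguished system is \emph{adapted} to $\rho$ if two consecutive paths $\gamma,\gamma'$ bound with $\rho$ a triangle containing no other point of $S$.

\begin{definition}
A \emph{matching functor} for $\rho$ is a functor $E:\A\to\langle\D_\gamma,\D_{\gamma'}\rangle\subset\D$ such that $\partial E=0$ and both projections of $E$ are equivalences.
\end{definition}

\begin{lemma}\label{lem:matching}
This notion does not depend on the adapted system. Moreover:
\begin{enumerate}[$(1)$]
\item $E$ is spherical, $\partial T_E\simeq\partial$, and $T_E(\D_\nu)=\D_{\tau_\rho^{-1}\nu}$ for every path $\nu$.
\item Matching functors for disjoint arcs have orthogonal images.
\item If the arcs of $E$ and $E'$ meet in exactly one common endpoint, then $E^\ra E'$ is an equivalence.
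\end{enumerate}
\end{lemma}
\begin{proof}
Identify both thimbles with $\A$, and write $a_1,a_2$ for the two copies of $a$. Since $\partial E=0$, their span is $\Dir(F,F)$ for a spherical functor $F$, and $Ea=\fib(a_1\to a_2)$ for the map corresponding to $\id_{Fa}$. It follows that
\begin{equation}\label{eq:matching}
E^\ra a_1=a,\qquad E^\ra a_2=C_Fa,\qquad C_E=C_F[-1],\qquad T_Ea_1=a_2,\qquad p_1T_Ea_2=C_Fa[1].
\end{equation}
As $C_F$ is fully faithful, $\Hom(T_Ea_2,b_2)=0$ for all $b$. So $T_E$ maps the two thimbles by equivalences onto those of the mutated pair. By directedness and $\partial E=0$, the image of $E$ is orthogonal on both sides to all other components, and $T_E$ fixes these. We have $\partial T_E\simeq\partial$, and $\partial$ is directed before and after the mutation. Hence $T_E$ is fully faithful between different components as well. This proves (1).

Two adapted systems are related by powers of $\tau_\rho$ and by braids in which the two strands move as a block. The former preserve the matching condition because $T_EE\simeq EC_E[1]$. The latter preserve it because mutation through another component fixes $E$.

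For (2) and (3) choose a system adapted to both arcs. Then (2) is the orthogonality just observed. In (3), suppose that $E$ joins the first two of three consecutive thimbles and $E'$ the last two. By orthogonality, $\Hom(Ea,E'b)=\Hom(Ea,b_2)=\Hom(a,C_Fb)$ and $\Hom(E'b,Ea)=\Hom(b_2,Ea)=\Hom(b,a)[-1]$.
\end{proof}

\section{Fronts}\label{sec:fronts}

\begin{definition}
A \emph{front} over a complex manifold $B$ is a reduced complex space $Y$ of pure dimension $\dim B$ with a holomorphic map $\pi:Y\to B$ with discrete fibers, a holomorphic function $v$, and a holomorphic lift $\lambda:Y\to T^*B$ of $\pi$. We require that $dv=\lambda$ on the smooth locus and that $(\lambda,v)$ is injective.
\end{definition}

Let $V\subset Y$ be open and finite over a connected open set $U\subset B$. A point $b\in U$ is \emph{regular} if $\pi$ is unramified over $b$ and $v$ is injective on the fiber $V_b$. The regular points form the complement $U^\circ$ of a hypersurface. We denote by $\Fix(V)$ the $\infty$-category of thimble systems on $v(V_b)$ fixed by the braid monodromy of $\pi_1(U^\circ,b)$. It is a full subcategory of all thimble systems and does not depend on $b$. Adding a function on $U$ to $v$ has no effect on it. Using the local fundamental group, we define $\Fix(Y,y)$ for the germ at a point $y$.

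Now let $b\in U$ be arbitrary, and let $\C$ be a thimble system at a nearby regular point. Its points cluster in small discs $O_c$ around the values $c\in v(V_b)$. We give $O_c$ the tail which runs to the right and passes just above any other such disc in its way.

\begin{lemma}\label{lem:local}
The system $\C$ is fixed by the local monodromy at $b$ if and only if each $\C_{O_c}$ is an orthogonal sum of systems $\C_z\in\Fix(Y,z)$, taken over the points $z\in V_b$ with $v(z)=c$.
\end{lemma}
\begin{proof}
The local monodromy is supported in the discs $O_c$, and mutation through an orthogonal component is trivial. So the condition is sufficient. Conversely, take a generic line through $b$ with coordinate $t$. The sheets through $z$ have the form $c+\lambda(z)t+o(t)$, and the slopes $\lambda(z)$ for fixed $c$ are distinct. Grouping the sheets by $z$ gives a coarser decomposition of $\C_{O_c}$, on which a loop in $t$ acts by the full twist. It is therefore an orthogonal sum, and each summand is fixed.
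\end{proof}

In particular there are \emph{restriction functors}
\[
\res:\Fix(V)\to\Fix(Y,z),\qquad\C\mapsto\C_z .
\]

We call $U=D\times P$ a \emph{tube} if $D$ is a disc, $P$ is a ball, and the front extends over $\partial D\times P$ and is regular there. The following is the classical argument of Zariski and van Kampen.

\begin{lemma}\label{lem:tube}
Let $U$ be a tube. For $q$ outside a proper analytic subset of $P$, the group $\pi_1(U^\circ)$ is generated by loops in $D\times\{q\}$. For arbitrary $q_0$, it is generated by the local fundamental groups of $U^\circ$ at the points of $D\times\{q_0\}$, joined to the base point inside this disc.
\end{lemma}
\begin{proof}
The hypersurface is finite over $P$. Over the complement of its discriminant, $U^\circ$ is a fiber bundle with a section near $\partial D$. The fundamental group of this bundle surjects onto $\pi_1(U^\circ)$, and loops in the section become trivial. For the second claim take a generic $q$ close to $q_0$.
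\end{proof}

\section{The categorified Legendre transform}\label{sec:legendre}

\subsection{Gale duality}

Let $(\alpha,\omega,h)$ be coordinates on $(\RR/2\pi)^2\times\RR$. A link $K$ in this space is \emph{monotone} if $\alpha$ and $\omega$ have positive derivatives along it. The points $e^{h+i(\alpha+\omega)}$ form a closed braid over the $\alpha$-circle, and we let $\Fix(K)$ denote the thimble systems fixed by it. The reflection $(\alpha,\omega,h)\mapsto(\omega,\alpha,-h)$ gives a second monotone link $K^\vee$. Let $m$ and $d$ be the numbers of strands of the two braids.

Perturb $K$ so that its projection to the torus is a generic diagram. Lift the diagram to the cylinder $\RR^2/\ZZ(2\pi,-2\pi)$, on which $\theta=\alpha+\omega$ is a real function. We draw $\alpha$ horizontally. A \emph{window} is a generic vertical or horizontal segment of length $2\pi$.

An object $\C\in\Fix(K)$ labels each edge of the diagram by a thimble. Its path runs radially outwards and then along a large circle, from the angle $\theta$ to a fixed base angle. The labels satisfy two conditions:
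\begin{enumerate}[(L1)]
\item The labels on a vertical window, read downwards, form a decomposition of $\C$.
\item At a crossing, the label of the upper strand and the span of the two labels do not change.
\end{enumerate}
These conditions determine all labels from those on one window by the mutation rule. Hence such labelings are the same as objects of $\Fix(K)$. For $K^\vee$ we use the same diagram, with horizontal windows read leftwards and with upper and lower strands exchanged.

\begin{proposition}\label{prop:gale}
Fix a horizontal window, and let $\B_1,\dots,\B_d$ be its labels from left to right. The assignment
\[
\C\longmapsto\Leg(\C)=\Dir(\B_1,\dots,\B_d)
\]
is an equivalence $\Fix(K)\to\Fix(K^\vee)$, where the window is labeled by the left dual decomposition.
\end{proposition}
\begin{proof}
A \emph{transversal} is a path in the cylinder which moves only to the right and downwards and avoids the crossings. It meets the diagram in a word of labels. Two transversals with the same ends are related by moves across crossings, and so are two closed transversals going once around the cylinder. A move replaces two consecutive letters by another decomposition of their span.

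For a closed transversal, let $\K$ be the kernel of the functor $\Sigma$ from the directed gluing of its word to $\C$. A move changes neither this gluing nor $\K$. The objects of $\K$ are filtrations of the zero object of $\C$ with graded pieces in the given labels. The paracyclic rotation of such filtrations therefore identifies the kernels for different starting points, compatibly with the projections up to shift. We identify the kernels along the family of circles $\theta=\mathrm{const}$. To a point $P$ of the diagram, with projection $p_P:\K\to\A_P$, we assign the label
\[
\A_P^\vee=(\ker p_P)^\perp\subset\K .
\]

Consider a closed transversal consisting of a horizontal and a vertical window, with word $\B_1,\dots,\B_d,\A_1,\dots,\A_m$. By (L1), $\Sigma$ is an equivalence on the span of the $\A_j$. Hence projection gives an equivalence
\begin{equation}\label{eq:kernel}
\K\simeq\Dir(\B_1,\dots,\B_d).
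\end{equation}
Starting the horizontal window just before $P$, we see that $p_P^\ra$ is fully faithful with image $\A_P^\vee$. Starting it just before a crossing, we see that the projection to the span $\langle\A,\B\rangle$ of its two labels has a fully faithful right adjoint too. The new labels at the crossing are the images under this adjoint of the left dual decompositions. If $(\A,\B)$ changes to $(\B,\Rm_\B\A)$, then the left dual changes from $(\Lm_\A\B,\A)$ to $(\A,\B)$. This is (L2) with the roles of the strands exchanged.

This rule determines the new labels on one side of a crossing from those on the other. They can therefore be computed from any closed transversal. By \eqref{eq:kernel}, on each horizontal window they form the left dual decomposition, which is (L1) for $K^\vee$. So $\Leg$ takes values in $\Fix(K^\vee)$.

Now apply the construction to $K^\vee$, using the vertical window above. The result is $\Dir(\A_m^\vee,\dots,\A_1^\vee)$. Let $G:\K\to\C$ be the projection to the span of the $\A_j$, so that $\A_j^\vee=G^\ra\A_j'$. We claim that $G^\ra$ is directed for $\langle\A_m',\dots,\A_1'\rangle$ and fully faithful on its components. This means that $\Hom(T_G\A_i',\A_j')=0$ for $j\le i$, or equivalently that $T_G\A_i'\subset\langle\A_{i+1},\dots,\A_m\rangle$. Under \eqref{eq:kernel}, $G$ is a shift of $\Sigma$. By \eqref{eq:product} it thus suffices to show that
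\[
\Lm_{\A_{i+1}}\cdots\Lm_{\A_m}\,\Lm_{\B_1}\cdots\Lm_{\B_d}\,\Lm_{\A_1}\cdots\Lm_{\A_{i-1}}=0 .
\]
This is the product along the closed transversal with one letter removed. It is invariant under moves, since $\Lm_\A\Lm_\B=\Lm_{\langle\A,\B\rangle}$. Deform this open transversal so that it runs first horizontally and then vertically. Its last $m$ letters then form the word of a vertical window, and their product is $\Lm_\C=0$.

The composite of the two transforms is therefore the inverse full twist, which is an equivalence. The same holds with $K$ and $K^\vee$ exchanged, so $\Leg$ is an equivalence.
\end{proof}

\subsection{Vanishing arcs of a plane curve}

Let $Z\subset\CC^2$ be a reduced curve germ with $m$ sheets over the $x$-axis, each of the form $y=ax^q+\dots$ with $a\neq0$ and $q>1$. It is a front with $v=y$. For small $\xi\ne0$ the function
\[
f_\xi=y-\xi x:Z\to\CC
\]
has a number $d$ of critical points outside the origin. They are nondegenerate and have distinct nonzero values $c_1,\dots,c_d$. As $\xi$ varies they form the \emph{dual front} $Z^\vee$.

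We regard the regular fibers of $f_\xi$ as sets of $m+d$ points in the $x$-plane, and fix a reference fiber. A path $\delta$ from some $c_i$ which avoids $0$ determines a vanishing arc $\rho(\delta)$ in this fiber, with monodromy $\tau_{\rho(\delta)}$. A path $\delta_0$ from $0$ determines a disc $O(\delta_0)$ containing the $m$ points which tend to the origin. For $c$ near $0$ these points are $x=(y_j(x)-c)/\xi$. So the monodromy around $0$ is supported in this disc and is conjugate to the braid of $Z$. We identify the systems on the disc which it fixes with $\Fix(Z,0)$.

\begin{proposition}\label{prop:arcs}
There are a distinguished system $\delta_1,\dots,\delta_d,\delta_0$ for $c_1,\dots,c_d,0$, a distinguished system $\gamma_1,\dots,\gamma_d,\gamma_0$ in the reference fiber, where $\gamma_0$ is a tail of $O=O(\delta_0)$, and paths $\nu_1,\dots,\nu_d$ in $O$ continued along this tail, such that:
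\begin{enumerate}[$(1)$]
\item The paths $\gamma_i,\nu_i$ and the arc $\rho(\delta_i)$ bound a triangle containing no other point.
\item The functor $\Leg(\C)=\Dir(\C_{\nu_1},\dots,\C_{\nu_d})$, with components assigned to $\delta_1,\dots,\delta_d$, is an equivalence $\Fix(Z,0)\to\Fix(Z^\vee,0)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Generic position.} Group the branches according to the leading terms of their sheets, and multiply $y$ on each group by a generic complex number of modulus one close to $1$. This changes the data in the statement by an isotopy. We may thus assume that leading terms which differ by a positive real factor are equal.

Put $u=y/x$ and fix a generic angle $\omega$. The subset $\arg u=\omega$ of $Z$ consists of $d$ arcs $r_i$ issuing from the origin. Let $\alpha_i$ be the limit of $\arg x$ on $r_i$, let $\theta_i=\alpha_i+\omega$, and let $y_i$ be the sheet containing $r_i$. For another sheet $y_j$, the leading term of $(y_j-y_i)/y_i$ either has nonzero exponent or is a constant outside $\RR_{>0}$. Since $\omega$ is generic, there is $\kappa>0$ such that for small $x$
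\begin{equation}\label{eq:cone}
|\arg x-\alpha_i|<\kappa\quad\Longrightarrow\quad|\arg(y_j(x)-y_i(x))-\theta_i|>\kappa .
\end{equation}

\emph{The dual braid.} For $t\in[0,1]$ and small $r$, the link $K_t=Z\cap\{|x|^{1-t}|u|^t=r\}$ is monotone in the coordinates $(\arg x,\arg u,\log|u/x|)$. The braid of $K_0$ is that of $Z$. The braid of $K_1^\vee$ is that of the values $w_i(\xi)$ of $y$ at the points where $u=\xi$.

No $K_t$ has a crossing on the circle $\arg u=\omega$. Indeed, $\alpha_i=\alpha_j$ only if the leading terms of $y_i$ and $y_j$ agree. In that case $\log(x_j/x_i)$, as a function of $u$, has a leading term $a'u^e$ with $e>0$, which is not real in the generic direction $\omega$. Comparing $r_i$ and $r_j$ on $K_t$ instead of $K_1$ changes $\log|u|$ by $O(|u|^e)$, and hence $\arg x$ by $o(|u|^e)$. In particular, the arcs $x(r_i)$ are disjoint away from the origin.

We compare $w_i$ with $-c_i$. On a sheet of exponent $q$, the ratio of the $x$-coordinates of the two corresponding points tends to $q^{1/(q-1)}$, and $-c_i/w_i$ tends to a positive constant depending only on $q$. Suppose that two sheets with the same leading term differ by $a'x^{q'}+\cdots$. To leading order, the values $w$ then differ by $-a'x^{q'}/(q-1)$ and the values $-c$ by $-a'x^{q'}$, evaluated at the respective points. So all leading terms of the points and of their differences agree up to positive factors. Linear interpolation is therefore an isotopy between the two braids, and it preserves the order of the arguments for $\arg\xi=\omega$.

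Choose a generic base direction $\alpha_0$, and number the $r_i$ counterclockwise from it. We have identified $\Fix(Z^\vee,0)$ with $\Fix(K_0^\vee)$, in such a way that the numbers $\arg(-c_i/\xi)$ come in the order of the points $r_i\cap K_0$ on the horizontal window starting at $(\alpha_0,\omega)$.

\emph{The arcs.} Let $\xi\to0$ with $\arg\xi=\omega$. Near $r_i$ we use the coordinate $s=u/\xi$, in which
\[
-f_\xi=\xi x(1-s)=w_i\,s^{1/(q-1)}(1-s)(1+o(1)).
\]
Let $\tilde\rho_i$ be the arc through the critical point lying over the segment $[0,c_i]$. It joins $s=0$ to $s=1$. By the formula, it eventually lies in any given thin rhombus with diagonal $[0,1]$. We choose the rhombus so thin that $\arg x$ and $\arg(-f_\xi)$ are within $\kappa$ of $\alpha_i$ and $\theta_i$ on it.

By \eqref{eq:cone}, the $x$-projection of the part of $\tilde\rho_i$ over $[c,c_i]$ contains no further point of $f_\xi^{-1}(c)$. It is thus the vanishing arc in this fiber. Again by \eqref{eq:cone}, the projection of the rhombus contains no further point of $f_\xi^{-1}(0)$. So for $c$ near $0$ the vanishing arc is isotopic to $x(r_i)$ outside a small disc $O$ around the origin. It crosses $\partial O$ in a direction tending to $\arg(-c_i/\xi)$ as $O$ shrinks. The two orders agree, so we may draw the vanishing arcs outside $O$ as disjoint radial segments. Inside $O$, multiplication by $\xi$ identifies the points up to isotopy with the fiber of $Z$ over $x=-c/\xi$. By \eqref{eq:cone} it takes the vanishing arc to the outward radial path from $y_i$.

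\emph{The paths.} In the plane of $-c/\xi$, let $\delta_0$ be the ray in the direction $\alpha_0$. Let $\delta_i$ run radially towards $0$, then clockwise on a small circle, and then outwards along $\delta_0$. The radii of these circles decrease with $i$. Define $\gamma_i$ and $\gamma_0$ in the same way in the $x$-plane, using the radial segments and circles just outside $O$. Let $\nu_i$ follow $\rho(\delta_i)$ from its inner end to $\partial O$ and then run clockwise to the tail. Then (1) holds by construction. Transport along $\delta_i$ shows that $\C_{\nu_i}$ is the label $\B_i$ of $r_i\cap K_0$. The outward radial paths from the $c_i$ form the left dual of $\delta_1,\dots,\delta_d$. So (2) follows from Proposition \ref{prop:gale}.
\end{proof}

\begin{lemma}\label{lem:recognize}
Let $(\D,\partial)$ be a spherical system on the reference fiber and let $E_i$ be matching functors for the arcs $\rho(\delta_i)$. Then projection to $\D_O$ induces an equivalence
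\[
\Dir(E_1,\dots,E_d)\simeq\Dir(\D_{\nu_1},\dots,\D_{\nu_d}).
\]
\end{lemma}
\begin{proof}
We have $\D=\langle\D_{\gamma_1},\dots,\D_{\gamma_d},\D_O\rangle$. An object in the image of $E_i$ has the form $e_i=\fib(n_i\to b_i)$ with $n_i\in\D_{\gamma_i}$ and $b_i\in\D_{\nu_i}$. For $i<j$, directedness gives $\Hom(n_i,e_j)=\Hom(\partial n_i,\partial e_j)=0$. Since also $\Hom(b_i,n_j)=0$, we obtain $\Hom(e_i,e_j)\simeq\Hom(b_i,b_j)$.
\end{proof}

\subsection{Change of polarization}

Let $Y$ be a germ of a front over the $b$-line. Write $\lambda=g\,db$, and assume that $b$, $g$ and $v$ vanish at the origin. Let $Y_\eps$ be the same curve with the projection and function
\[
b_\eps=b-\eps g,\qquad v_\eps=v-\eps g^2/2 .
\]
It is again a front. Fix a small disc $D$ and let $\eps\neq0$ be much smaller. Then $Y_\eps$ and $Y$ have the same braid over $\partial D$, so that $\Fix(Y_\eps|D)\subset\Fix(Y,0)$. In general $Y_\eps$ has fewer sheets through the origin than $Y$, and has additional cusps and crossings over $D$.

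\begin{theorem}\label{thm:curve}
\begin{enumerate}[$(1)$]
\item $\Fix(Y_\eps|D)=\Fix(Y,0)$.
\item The functor $\res:\Fix(Y_\eps|D)\to\Fix(Y_\eps,0)$ is an equivalence.
\end{enumerate}
\end{theorem}
\begin{proof}
Replacing $(g,v)$ by $(g+ab,v+ab^2/2)$ changes the family $Y_\eps$ only by a reparametrization and by functions on the base. So we may assume that $g$ is nonconstant on each branch. Put $x=-g$ and $y=v+bx$. Then $dy=b\,dx$, so $(x,y)$ defines a curve $Z$ as above with $Z^\vee=Y$. The front $Y_\eps$ is formed by the critical values of
\[
f_{\xi,\eps}=y-\xi x+\eps x^2/2,\qquad\xi=b_\eps .
\]
For small $\eps\neq0$, the equation $db/dx=-\eps$ has only simple solutions outside the origin. Hence all critical points of $f_{\xi,\eps}$ outside the origin have type $A_1$ or $A_2$.

\emph{Realization by matching functors.} Let $\C\in\Fix(Z,0)$, and start at $\xi\in\partial D$ and $\eps=0$. With $(\tilde\C,\partial)$ as in Lemma \ref{lem:unfold}, we define a spherical system on the reference fiber by
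\[
\D=\Dir(\partial|\tilde\C_{\nu_1},\dots,\partial|\tilde\C_{\nu_d},\partial),
\]
the components being assigned to $\gamma_1,\dots,\gamma_d$ and $O$. The thimbles for $\gamma_i$ and $\nu_i$ are copies of each other, which gives matching functors $E_i$ for $\rho(\delta_i)$. By Lemma \ref{lem:recognize}, $\K=\Leg(\tilde\C)$ is the spherical system $\Sigma:\Dir(E_1,\dots,E_d)\to\D$. We claim:
\begin{enumerate}[(a)]
\item For every path $\delta$ from a critical value which avoids $0$, the functor $\Sigma|\K_\delta$ is a matching functor for $\rho(\delta)$.
\item For every path $\delta_0$ from $0$, the system $\D_{O(\delta_0)}$ is equivalent to $\tilde\C$, under an identification of discs which respects the monodromy and does not depend on $\C$.
\end{enumerate}
Both hold for the initial distinguished system, so it suffices to check the elementary moves. If a path is moved across a critical value with matching functor $E$ and arc $\rho$, its arc or disc changes by $\tau_\rho^{\pm1}$. By Lemmas \ref{lem:hurwitz} and \ref{lem:matching}(1), this agrees with the effect of $T_E^{\mp1}$. If $\delta$ is moved across $0$, then $\K_\delta$ is unchanged. Its arc changes by the monodromy supported in $O(\delta_0)$, which fixes $\D$ by (b). This proves the claim. Properties (a) and (b) persist when we move $(\xi,\eps)$ while keeping $\xi\neq0$ and the critical values distinct and nonzero. We move first to the given $\eps$, and then inside $D$.

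\emph{Proof of $(1)$.} We check the condition of Lemma \ref{lem:local} for $\K$ at a point $\xi_0\in D$. Distinct points $z$ of $Y_\eps$ over $\xi_0$ with the same value have distinct $x$-coordinates. The vanishing arcs arising from them lie in disjoint discs. By Lemma \ref{lem:matching}(2), the corresponding thimbles generate orthogonal summands $\K_z$. At an $A_1$ point there is no monodromy. At an $A_2$ point the monodromy is $\sigma^3$, and the two arcs meet in one endpoint. So $\K_z$ is fixed by Lemma \ref{lem:matching}(3).

At the origin we apply Proposition \ref{prop:arcs} to the curve $(x,y+\eps x^2/2)$, whose dual is the germ of $Y_\eps$. Together with the identification in (b), it gives an equivalence $e:\Fix(Z,0)\to\Fix(Y_\eps,0)$. By (a) and Lemma \ref{lem:recognize}, the summand at the origin is naturally equivalent to $e(\tilde\C)$, and is therefore fixed.

So $\K$ lies in $\Fix(Y_\eps|D)$, and so does its direct summand $\Leg(\C)$. As $\Leg$ is essentially surjective, (1) follows.

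\emph{Proof of $(2)$.} We have just obtained a natural equivalence
\begin{equation}\label{eq:graded}
\bigoplus_{k}\res\Leg(\C^{(k)})\;\simeq\;\bigoplus_k e(\C^{(k)}).
\end{equation}
All thimbles of $\D$ and $\K$ inherit a grading by $k$ through mutation. Call an equivalence between thimbles \emph{homogeneous} if it shifts this grading by an integer independent of $\C$. The projections of the initial $E_i$ are homogeneous, and so are the cotwists of $\partial$. By \eqref{eq:matching} and induction, the twists on each thimble and the projections of all matching functors occurring above are homogeneous. Hence \eqref{eq:graded} shifts the grading of the $i$th component by an integer $k_i$ independent of $\C$.

Let $I_k=\{i:k_i=k\}$. The summands on the left of \eqref{eq:graded} are orthogonal. So the components of $e(\C)$ belonging to different sets $I_k$ are orthogonal. As $e$ is an equivalence, $\Fix(Z,0)$ is the finite product of the subcategories $\Fix_k$ on which the components of $e(\C)$ outside $I_k$ vanish. These components are thimbles of $\C$, so the full twist preserves each $\Fix_k$. On $\Fix_k$, formula \eqref{eq:graded} gives $\res\Leg(\C)\simeq e(\C^{(k)})$. Therefore $\res\circ\Leg$ is an equivalence, and so is $\res$.
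\end{proof}

\section{The sheaf of perverse schobers}\label{sec:sheaf}

\subsection{Test functions}

Let $X$ be a complex manifold and $\Lambda\subset T^*X\times\CC$ a closed complex Legendrian subvariety for the form $dt-\xi\,dx$. Conic Lagrangians in $T^*X$ are the case $t=0$. A \emph{critical point} of a holomorphic function $\varphi$ is a point $p=(x,\xi,t)\in\Lambda$ with $d\varphi(x)=\xi$. Its \emph{value} is $\varphi(x)-t$. Let $\T$ be the set of pairs $(p,\varphi)$, where $\varphi$ is a germ with $p$ as an isolated critical point.

A finite-dimensional affine space $H$ of functions on a connected open subset of $X$ is \emph{ample} if its space of directions $\vec H$ contains a coordinate system on that subset. Let $Y_H\subset\T$ consist of the pairs with $\varphi\in H$. It is open in an affine bundle over an open part of $\Lambda$. It is a front over $H$, with $v$ the critical value and $\lambda$ the evaluation at $x$. Adding the constants to $\vec H$ changes none of the categories $\Fix$, and we do so when convenient.

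\begin{theorem}\label{thm:invariance}
Let $y=(p,\varphi)\in Y_H$.
\begin{enumerate}[$(1)$]
\item For every ample $H'\subset H$ containing $\varphi$ we have $\Fix(Y_H,y)=\Fix(Y_{H'},y)$.
\item For every $y'=(p,\psi)\in Y_H$ sufficiently close to $y$, the functor $\res:\Fix(Y_H,y)\to\Fix(Y_H,y')$ is an equivalence.
\end{enumerate}
\end{theorem}

We prove the two parts in the next two subsections. Call $g\in\vec H$ \emph{good} if $g(x)=0$ and $\varphi+bg$ is regular for the germ at $y$ for small $b\ne0$. Generic elements vanishing at $x$ are good. Let $Y$ be the restriction of the germ to the line $\varphi+bg$; it is a polar curve, with $\lambda=g\,db$. Since
\[
d(\varphi+bg+\eps g^2/2)=d\varphi+(b+\eps g)\,dg,
\]
the front over the parallel line $\varphi+bg+\eps g^2/2$ is precisely $Y_\eps$.

\subsection{Independence of the perturbations}

\begin{proof}[Proof of Theorem \ref{thm:invariance}$(1)$]
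Choose coordinates in $\vec H'$. It suffices to show that a system fixed by the monodromy of the linear perturbations of $\varphi$ is fixed by that of $H$.

We first show that if $\C$ is fixed for an ample space $H_0$ and $g\in\vec H_0$ is good, then $\C$ is fixed for $H_0+\CC g^2$. We may assume $g^2\notin\vec H_0$. Choose a small tube in the larger space, with discs in the direction $g$. By Lemma \ref{lem:tube}, there is $\psi\in H_0$ such that, for all small $\eps\neq0$, the disc through $\psi+\eps g^2/2$ generates the monodromy of the tube. Consider one of the finitely many irregular points of the disc through $\psi$. Near it, Lemma \ref{lem:local} for $H_0$ splits the clusters into orthogonal summands $\C_z$, each fixed by its local monodromy along the disc. By Theorem \ref{thm:curve}(1), each $\C_z$ is fixed by all the monodromy into which this splits on the perturbed disc. The same then holds for their sums, and hence for $\C$.

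The squares of good elements span all products of elements of $\vec H_0$ vanishing at $x$. By iteration, $\C$ is fixed for the perturbations by polynomials of any bounded degree.

Finally fix a good linear function $g$, a small disc $D$, and a small closed polydisc around $x$. There is $\eta>0$ such that the functions $\varphi+bg+f$, with $b\in D$ and $|f|<\eta$ on the polydisc, form a tube when $f$ ranges over any finite-dimensional space. By Lemma \ref{lem:tube}, the monodromy of each of these tubes is its local monodromy at $\varphi$. A small loop of regular functions $\varphi+f$ in $H$ is homotopic, through regular functions, to the loop obtained by replacing $f$ by a Taylor polynomial of high degree. That loop lies in one of the tubes of polynomials, so it fixes $\C$.
\end{proof}

\subsection{Independence of the test function}

\begin{proof}[Proof of Theorem \ref{thm:invariance}$(2)$]
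By part (1) we may enlarge $H$ freely. First let $\psi=\varphi+\eps g^2/2$ with $g$ good and $\eps$ small. We have full subcategories and a functor
\[
\Fix(Y_H,y)\subset\Fix(Y_\eps|D)\xrightarrow{\ \res\ }\Fix(Y_\eps,0)\supset\Fix(Y_H,y').
\]
The functor is an equivalence by Theorem \ref{thm:curve}(2). It remains to show that $\C\in\Fix(Y_\eps|D)$ lies in $\Fix(Y_H,y)$ whenever $\res\C$ lies in $\Fix(Y_H,y')$. By Lemma \ref{lem:tube} we must check the local monodromy of $Y_H$ at the points of the disc through $\psi$. The orthogonal splittings required by Lemma \ref{lem:local} exist, by the same lemma for $Y_\eps$. The summand at $y'$ is fixed by assumption.

At every other point, $Y_\eps$ has either one sheet, or two ramified sheets for which $(v_1-v_2)^2$ vanishes to order three. In the second case $Y_H$ is locally a ramified double cover. Since $dv=\lambda$ is holomorphic, $(v_1-v_2)^2$ vanishes to order at least three along its branch locus. This locus is therefore smooth and transverse to the disc, and there are no other irregular points. So the local monodromy groups of $Y_H$ and $Y_\eps$ agree. This proves the assertion for $\psi$.

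In general, $\psi-\varphi$ ranges over a finite-dimensional space of functions which, up to constants, vanish to second order at $x$. After enlarging $H$, this space lies in the span of the constants and of squares $g_1^2,\dots,g_r^2$ of good elements. The $g_i$ remain good at all nearby points $(p,\psi)$. By the first case, the property that $\res$ from $y$ to $(p,\psi)$ is an equivalence is locally constant along each line in a direction $g_i^2$. Every nearby $\psi$ is reached along $r$ short segments of such lines, up to a constant.
\end{proof}

\begin{lemma}\label{lem:contractible}
Every $p\in\Lambda$ admits a test function. Every map from a sphere to the fiber of $Y_H$ over $p$ is nullhomotopic in the fiber of $Y_{H'}$ for some $H'\supset H$.
\end{lemma}
\begin{proof}
This is an instance of Tougeron's argument \cite{To72}. Among the $l$-jets at $x$ with differential $\xi$, those for which the critical locus has length at least $l$ at $p$ form an algebraic set $W_l$. The differentials of the homogeneous polynomials of any positive degree span the cotangent spaces away from $x$. By a dimension count, every jet therefore extends to a function with an isolated critical point at $p$. So the preimage of an irreducible component of $W_l$ is not contained in $W_{l'}$ for large $l'$, and the codimension of $W_l$ tends to infinity. Take $l$ so large that the sphere avoids $W_l$ and that the codimension exceeds its dimension by at least two. If $H'$ surjects onto the $l$-jets, then a generic ball bounding the sphere avoids $W_l$.
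\end{proof}

\subsection{Gluing}

We first make the restriction functors coherent. A \emph{cell} at $y\in Y_H$ is a neighborhood $V$ which is finite over its connected image, contains no other point of the fiber of $y$, and satisfies $\Fix(V)=\Fix(Y_H,y)$. We regard cells as subsets of $\T$. Let $V'\subset V$ be a cell at $y'$, possibly for a smaller ample space. We write $V'\prec V$ if, over $\pi(V')$, the front $V$ is a disjoint union of neighborhoods $V_z$ of the points $z$ in the fiber of $y'$, with $V_{y'}=V'$ and $|v-v(z)|<\delta$ on $V_z$. Here $10\delta$ is smaller than every nonzero difference of real or imaginary parts of the $v(z)$. This relation holds for all sufficiently small cells at $y'$. Let $\mathcal S$ be the simplicial set of chains $V_0,\dots,V_k$ with $V_j\prec V_i$ for all $i<j$.

\begin{lemma}
The restriction functors extend to a diagram $\Fix:\mathcal S\to\mathbf{Cat}_\infty$.
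\end{lemma}
\begin{proof}
Let $\C\in\Fix(V)$ and $y'\in V$. At a regular point near $\pi(y')$, consider the horizontal paths, tilted slightly upwards. Let $\M_{y'}$ be generated by their thimbles in the clusters of those $z$ with $v(z)-v(y')\in\RR_{\ge0}$. Define $\N_{y'}$ in the same way, omitting $z=y'$. By Lemma \ref{lem:local}, these subcategories do not depend on the regular point, and $\M_{y'}/\N_{y'}\simeq\C_{y'}$.

For a chain $V,V',V''$, restriction in two steps gives a second pair of subcategories of $\C$, by taking preimages in $\M_{y'}$. By the choice of $\delta$, this pair contains the pair $\N_{y''}\subset\M_{y''}$. It arises from it by adding the same thimbles to both members. Some of these lie above or below the whole horizontal strip of $y''$. The others lie, modulo the clusters to the right of $y'$, in summands orthogonal to $\C_{y'}$. Neither kind changes the quotient.

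Now $\Fix(V)$ is a localization of the $\infty$-category of pairs $\N\subset\M$ with a fixed thimble system on $\M/\N$. On pairs, restriction is given by passing to full subcategories. The comparison maps are inclusions, so they commute strictly for longer chains, and they become equivalences in the localizations. This defines a simplicial functor from $\mathfrak C[\mathcal S]$ to marked simplicial sets, which gives the diagram.
\end{proof}

We use sheaves with values in $\mathbf{Cat}_\infty$ on locally compact metrizable spaces of finite dimension. Their equivalences are detected on stalks, and their sections over a compact set are the colimit of the sections over its neighborhoods \cite[\S\S7.1--7.3]{Lu09}.

A map $s:T\to\T$ from such a space is \emph{tame} if it factors locally through a continuous map to some $Y_H$. Let $s^*\Fix$ be the sheaf on $T$ associated with the presheaf
\[
W\longmapsto\colim_{V\supset s(W)}\Fix(V),
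\]
where the colimit is taken over the corresponding full simplicial subset of $\mathcal S$.

\begin{lemma}\label{lem:stalk}
If $s$ factors through $Y_H$ near $t$, then the stalk of $s^*\Fix$ at $t$ is $\Fix(Y_H,s(t))$. If $s$ lies over a single point of $\Lambda$, then $s^*\Fix$ is locally constant.
\end{lemma}
\begin{proof}
The stalk is the colimit over the cells containing the image of a neighborhood of $t$. Consider those which belong to spaces containing $H$. For any finite number of them, a small cell of $Y_H$ at $s(t)$ is $\prec$ each of them. So the colimit over these cells is $\Fix(Y_H,s(t))$. The possible germs $H$ form a filtered poset, and by Theorem \ref{thm:invariance}(1) the maps between these partial colimits are equivalences. This gives the first claim. The second follows from Theorem \ref{thm:invariance}(2).
\end{proof}

\begin{definition}\label{def:schober}
For $\Omega\subset\Lambda$ open, let $\mathrm{Test}(\Omega)$ be the simplicial set of tame maps $s:\Delta^k\times\Omega\to\T$ over $\Omega$. The sheaf $\Sch_\Lambda$ of \emph{perverse schobers} is the sheaf associated with
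\[
\Omega\longmapsto\colim_{s}\ \Gamma(\Delta^k\times\Omega,s^*\Fix),
\]
where the colimit is taken over the opposite of the category of simplices of $\mathrm{Test}(\Omega)$.
\end{definition}

\begin{theorem}\label{thm:main}
For every tame section $s:\Omega\to\T$, the canonical map $s^*\Fix\to\Sch_\Lambda|\Omega$ is an equivalence. In particular, for every $(p,\varphi)\in\T$ and every ample $H$ containing $\varphi$,
\[
(\Sch_\Lambda)_p\simeq\Fix(Y_H,(p,\varphi)).
\]
\end{theorem}
\begin{proof}
The stalk at $p$ is the colimit, over the simplices $s$ of the stalk $\mathrm{Test}_p$, of the sections of $s^*\Fix$ over $\Delta^k\times\{p\}$. By Lemma \ref{lem:stalk}, all maps in this diagram are equivalences. It remains to see that $\mathrm{Test}_p$ is contractible. A germ of a tame map along $\partial\Delta^k\times\{p\}$ factors through a single $Y_H$. After enlarging $H$, it extends over $\Delta^k\times\{p\}$ by Lemma \ref{lem:contractible}. It then extends to a neighborhood, since $Y_H$ is open in an affine bundle.

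If $H$ consists of the linear perturbations of $\varphi$, then $Y_H\to\Lambda$ is an open embedding, and its inverse is a tame section through $(p,\varphi)$. The case of general $H$ follows from Theorem \ref{thm:invariance}(1).
\end{proof}

\begin{remark}\label{rem:two}
The restriction functors commute with $\C\mapsto\Fun(\Delta^k,\C)$. So the equivalences of Theorem \ref{thm:invariance} are also equivalences of $(\infty,2)$-categories, with all natural transformations as $2$-morphisms. The proofs apply equally to presentable categories linear over a commutative ring spectrum, if one uses all sequences in Lemma \ref{lem:unfold}.
\end{remark}

\section{Comparison results}\label{sec:comparison}

\subsection{Spherical complexes}

\begin{theorem}
Let $\Lambda\subset T^*\CC^n$ be the union of the conormal bundles of the subspaces $\CC^k$, $0\le k\le n$. Then $\Gamma(\Lambda,\Sch_\Lambda)$ is equivalent to the $\infty$-category of spherical complexes $\B_n\to\dots\to\B_0$, with the chain maps that commute with right adjoints.
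\end{theorem}
\begin{proof}
The functions $\sum_i(x_i^2/2+b_ix_i)$ give a tame section over all of $\Lambda$. Their critical values are $v_k=-\sum_{i\le k}b_i^2/2$ for $0\le k\le n$. By homogeneity the sheaf is constant along the real rays from the origin, so its global sections agree with its stalk there. The regular locus is a $(\ZZ/2)^n$-covering of the space of ordered configurations up to translation. Its monodromy group $\Gamma$ consists of the pure braids in which the strands $k-1$ and $k$ have even linking number for all $k$.

Call a decomposition $\langle\B_0,\dots,\B_n\rangle$ \emph{linear} if $\Hom(\B_i,\B_j)=0$ for $j\ge i+2$. The gluing functor from $\B_k$ to $\langle\B_0,\dots,\B_{k-1}\rangle$ then takes values in $\B'_{k-1}\simeq\B_{k-1}$. By induction, linear decompositions are the same as sequences of adjointable functors $d_k:\B_k\to\B_{k-1}$, where $\Hom(a,b)=\Hom(a,d_kb)$. Morphisms correspond to chain maps commuting with all adjoints. For spherical $d_k$ it suffices to require this for the right adjoints, since the others differ from $d_k$ or $d_k^\ra$ by twists. Moreover
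\begin{equation}\label{eq:dsquared}
d_{k-1}d_k=0\iff\Hom(\B_{k-2},\Lm_{\B_{k-1}}\B_k)=0\iff\Hom(\Rm_{\B_{k-1}}\B_{k-2},\B_k)=0 .
\end{equation}

Write $\sigma_k$ for the mutation of $(\B_{k-1},\B_k)$. The group $\Gamma$ contains the $\sigma_k^4$ and the full twists along all arcs between nonconsecutive points. A decomposition fixed by $\Gamma$ is therefore linear, satisfies \eqref{eq:dsquared}, and has spherical $d_k$.

For the converse, let $A_{ij}$ be the standard generators of the pure braid group. Its quotient by the $A_{ij}$ with $j\ge i+2$ is abelian, because the full twist on three strands is central. So $\Gamma$ is normally generated by these $A_{ij}$ and the $\sigma_k^4$. All of them fix the decomposition of a spherical complex. It thus suffices to show that $\sigma_k^2$ takes spherical complexes to spherical complexes.

Since $\sigma_k^4$ acts trivially, the new components are $\Rm_{\B_k}\B_{k-1}$ and $\Lm_{\B_{k-1}}\B_k$. The new decomposition is linear by \eqref{eq:dsquared}. Its conditions $d_{k-1}d_k=0$ and $d_kd_{k+1}=0$ say that the old one is linear. The new $d_k$ is spherical because the pair is still fixed by $\sigma_k^4$. The other differentials are unchanged under the mutation equivalences.
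\end{proof}

By \cite{He26}, these schobers are equivalently the $2$-paracyclic stable $\infty$-categories whose normalized chains vanish above degree $n$.

\subsection{Isolated hypersurface singularities}

\begin{corollary}\label{cor:smooth}
On the smooth locus of $\Lambda$, the sheaf $\Sch_\Lambda$ is locally constant with stalk $\St$. For every isolated hypersurface singularity $\varphi$, taking a thimble is an equivalence from the decompositions fixed by $\Gamma_\varphi$ to $\St$.
\end{corollary}
\begin{proof}
At a smooth point choose a test function whose graph is transverse to $\Lambda$. Its front has one sheet, so Theorem \ref{thm:main} gives the first claim. For the second, let $\Lambda$ be the zero section and use the linear perturbations of $\varphi$. Restriction to a nearby Morse point takes a thimble, and it is an equivalence by the first claim.
\end{proof}

So there is a unique decomposition fixed by $\Gamma_\varphi$ with a given stable $\infty$-category $\A$ as its thimble. For $\varphi=x^{n+1}$, Proposition \ref{prop:arcs} identifies it with $\Dir(\A,\dots,\A)$, which is Waldhausen's $S_n(\A)$.

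\subsection{The Radon transform}

Let $Y$ be a germ of a front over $\CC^n$, regarded as a Legendrian through the origin with coordinates $(x,\xi,t)$. Assume that $\xi$ is finite on $Y$. Then the points $(\xi,x,\xi x-t)$ form the dual front $Y^\vee$. Geometrically, $Y$ and $Y^\vee$ are the conormals of projectively dual hypersurface germs. In our notation, a microlocal schober in the sense of \cite{Ok26} is an object of $\Fix(Y,0)$ with an autoequivalence which acts on the decomposition as the full twist. These form the homotopy fixed points $\Fix(Y,0)^{h\ZZ}$. For $n=1$, in view of Remark \ref{rem:two}, the following is the invariance predicted in \cite[Conjecture 1.8]{Ok26}.

\begin{corollary}
There are equivalences $\Fix(Y,0)\simeq\Fix(Y^\vee,0)$ and $\Fix(Y,0)^{h\ZZ}\simeq\Fix(Y^\vee,0)^{h\ZZ}$.
\end{corollary}
\begin{proof}
For $\Lambda=Y$, the linear perturbations of the test function $0$ have the front $Y^\vee$, and conversely. Let $Q$ be a generic symmetric matrix. The test functions $xQx/2$ for $Y$ and $\xi Q^{-1}\xi/2$ for $Y^\vee$ give the fronts with projections and values
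\[
(\xi-Qx,\ \xi x-t-xQx/2)\qquad\text{and}\qquad(x-Q^{-1}\xi,\ t-\xi Q^{-1}\xi/2).
\]
These differ by a linear change of the base, a function on the base and the sign of $v$. Theorem \ref{thm:invariance} and Lemma \ref{lem:contractible} now connect $\Fix(Y,0)$ and $\Fix(Y^\vee,0)$ by a zigzag of restriction functors which are equivalences.

The full twist is the product of the full twist of a cluster and a braid which moves the cluster as a block. The latter acts on the category of the cluster by mutation equivalences. So restriction commutes naturally with the full twist, which gives the second claim.
\end{proof}

\subsection{Grothendieck groups}

\begin{proposition}\label{prop:kzero}
Let $\Lambda\subset T^*X$ be conic, let $\varphi$ be a test function at a point $p=(x,0)$, and let $\C$ be the system corresponding to an object of $(\Sch_\Lambda)_p$. Let $\mathbf k$ be a field such that $K_0(\C)\otimes\mathbf k$ is finite-dimensional. Then $\C$ determines a germ at $x$ of a perverse sheaf with singular support in $\Lambda$, whose Morse groups are the spaces $K_0(\C_\gamma)\otimes\mathbf k$.
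\end{proposition}
\begin{proof}
Let $V\to U$ be a cell for the linear perturbations $\varphi_b$ of $\varphi$. For $(b,t)\in U\times\RR$, let $\C_{b,t}$ be generated by the horizontal thimbles in the clusters with $\operatorname{Re}v>t$. The spaces $K_0(\C_{b,t})\otimes\mathbf k$ form a subsheaf $G$ of a constant sheaf.

By Lemma \ref{lem:local}, near $(b,t)$ and modulo a constant sheaf, $G$ is the sum of the corresponding sheaves $G_z$ for the points $z\in V_b$ with $\operatorname{Re}v(z)=t$. The stalks of $G_z$ can only grow along a path on which $t-\operatorname{Re}v$ decreases for all sheets through $z$. Near $(b,t)$ this applies to a cone of directions arbitrarily close to the half space $dt<\operatorname{Re}\lambda(z)$. By the microlocal cut-off lemma \cite[Proposition 5.2.3]{KaS90}, the singular support of $G_z$ at $(b,t)$ lies in the ray of $dt-\operatorname{Re}\lambda(z)$.

The hypersurface $t=s+\operatorname{Re}\varphi_b(x)$ defines a contact transformation between $U\times\RR$ and $X\times\RR$. It takes these rays to the cone over $\Lambda\times\{ds\}$ at $s=0$. Its quantization \cite[Theorem 7.2.1]{KaS90} takes $G$ to an object which, by \cite[Proposition 6.6.1]{KaS90}, is microlocally the direct image of a germ $F$ on $X\times\{0\}$ with singular support in $\Lambda$. Up to a common shift, the Morse groups of $F$ at the Morse points of the $\varphi_b$ are the jumps of $G$. These are the spaces $K_0(\C_\gamma)\otimes\mathbf k$, placed in a single degree. Every local component of $\Lambda$ over $x$ contains $p$, so a shift of $F$ is perverse by \cite[Theorem 10.3.12]{KaS90}.
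\end{proof}

\section{Outlook}

With Definition \ref{def:schober}, the earlier definitions of perverse schobers become statements that can be proven or refuted. We have done this for spherical functors and spherical complexes. We have not treated the Beck-Chevalley cubes of \cite{CDW23} or the schobers of \cite{BKS18,DW25}. For these, Theorem \ref{thm:main} reduces the local comparison to the study of one explicit subgroup of a braid group. Proposition \ref{prop:kzero} concerns germs only, and we have not glued these germs to a global perverse sheaf.

Corollary \ref{cor:smooth} attaches a category to every isolated singularity, with arbitrary stable coefficients and without the use of holomorphic curves. We expect it to be the familiar one:

\begin{conjecture*}
If the thimble is the category of perfect complexes over a field, then the category of Corollary \ref{cor:smooth} is the Fukaya-Seidel category of $\varphi$, up to passing to the opposite category.
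\end{conjecture*}

\end{document}
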